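\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\dd}{\,\mathrm{d}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Sharp estimates for restricted projections]{A sharp exceptional set estimate for restricted projections in $\R^{3}$}
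\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be a non-degenerate $\mathcal{C}^{2}$-curve on $S^{2}$, and let $\rho_{\theta}$ be the orthogonal projection to the line spanned by $\gamma(\theta)$. We prove that if $K \subset \R^{3}$ is analytic and $0 \leq s \leq \min\{\Hd K,1\}$, then
\[ \Hd \{\theta : \Hd \rho_{\theta}(K) < s\} \leq \max\{0,\, s - \tfrac{1}{3}\Hd K,\, 2s - \Hd K\}. \]
For the circle studied by K\"aenm\"aki, Orponen and Venieri, this bound is optimal for all values of $s$ and $\Hd K$. It proves, in a stronger form, a conjecture of Green, Harris, Ou, Ren and Tammen. We also obtain the optimal bound for projections to the planes $\gamma(\theta)^{\perp}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The aim of this paper is to determine how many exceptional directions there can be in the restricted projection problem in $\R^{3}$. On a short range of scales, the problem turns out to consist of two planar projection problems, and the sharp theorem of K. Ren and H. Wang \cite{RW} applies to both. Most of the work goes into combining these local estimates without loss.

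Let $J \subset \R$ be an interval, and let $\gamma \colon J \to S^{2}$ be a $\mathcal{C}^{2}$-curve which is \emph{non-degenerate} in the sense of K. F\"assler and T. Orponen \cite{FO}:
\begin{equation}\label{curvature}
\det(\gamma(\theta),\dot{\gamma}(\theta),\ddot{\gamma}(\theta)) \neq 0, \qquad \theta \in J.
\end{equation}
The model case is the circle
\begin{equation}\label{circle}
\gamma(\theta) = \tfrac{1}{\sqrt{2}}(\cos \theta,\sin \theta,1), \qquad \theta \in [0,2\pi).
\end{equation}
Write $\rho_{\theta}(z) := \gamma(\theta) \cdot z$, and let $\pi_{\theta}$ be the orthogonal projection to $\gamma(\theta)^{\perp}$. We study the exceptional sets
\[ E^{1}_{s}(K) := \{\theta \in J : \Hd \rho_{\theta}(K) < s\}, \qquad E^{2}_{s}(K) := \{\theta \in J : \Hd \pi_{\theta}(K) < s\}. \]
J. Green, T. Harris, Y. Ou, K. Ren and S. Tammen proposed the following analogue of Oberlin's planar conjecture; see \cite[Conjecture 1.4]{GHORT}.

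\begin{conjecture}\label{conj}
Let $\gamma$ be the circle \eqref{circle}. If $K \subset \R^{3}$ is a Borel set and $0 \leq s \leq \min\{\Hd K,1\}$, then $\Hd E^{1}_{s}(K) \leq \max\{0,(3s - \Hd K)/2\}$.
\end{conjecture}

The earlier results are as follows. We abbreviate $\alpha := \Hd K$.
\begin{itemize}
\item[(i)] A. K\"aenm\"aki, T. Orponen and L. Venieri \cite{KOV} proved that $\Hd E^{1}_{s}(K) \leq (\alpha + s)/(2\alpha)$ for the circle \eqref{circle} and $s < \alpha \leq 1$. This gave a Marstrand-type theorem for that curve.
\item[(ii)] M. Pramanik, T. Yang and J. Zahl \cite{PYZ} proved that $\Hd E^{1}_{s}(K) \leq s$ for $s < \min\{\alpha,1\}$ and all non-degenerate $\mathcal{C}^{2}$-curves.
\item[(iii)] S. Gan, L. Guth and D. Maldague \cite{GGM} proved that $\Hd E^{1}_{s}(K) \leq \max\{0,1 + (s - \alpha)/2\}$ for $s \leq 1$. Recently, X. Xie \cite{Xie} established the counterpart of the case $s = 1$ for circular and cinematic Furstenberg sets.
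\item[(iv)] The set $E^{1}_{\alpha/3}(K)$ has dimension zero. This follows from the work of W. He \cite{He}; see \cite[Proposition 1.3]{GHORT}.
\item[(v)] For planes, S. Gan, S. Guo, L. Guth, T. Harris, D. Maldague and H. Wang \cite{GGGHMW} proved that $\Hd E^{2}_{s}(K) \leq \max\{0,1 + s - \alpha\}$ for $s < 2$.
\end{itemize}
Thus Conjecture \ref{conj} was known at the endpoints $s = \alpha/3$ and $s = \min\{\alpha,1\}$. Our main result proves it in full, with a better bound.

\begin{thm}\label{main}
Let $\gamma$ be a $\mathcal{C}^{2}$-curve satisfying \eqref{curvature}, and let $K \subset \R^{3}$ be analytic. If $0 \leq s \leq \min\{\Hd K,1\}$, then
\begin{equation}\label{lineBound}
\Hd E^{1}_{s}(K) \leq \max\{0,\, s - \tfrac{1}{3}\Hd K,\, 2s - \Hd K\}.
\end{equation}
If $0 \leq s \leq \min\{\Hd K,2\}$, then
\begin{equation}\label{planeBound}
\Hd E^{2}_{s}(K) \leq \max\{0,\, s - \tfrac{2}{3}\Hd K,\, 2s - \Hd K - 1\}.
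\end{equation}
\end{thm}

Neither estimate can be improved:

\begin{thm}\label{sharp}
Let $\gamma$ be the circle \eqref{circle}, let $k \in \{1,2\}$, $\alpha \in (0,3]$ and $0 \leq s \leq \min\{\alpha,k\}$. The supremum of $\Hd E^{k}_{s}(K)$ over compact sets $K \subset \R^{3}$ with $\Hd K = \alpha$ equals the right hand side of \eqref{lineBound} if $k = 1$, and that of \eqref{planeBound} if $k = 2$.
\end{thm}

\begin{remark}
The bound \eqref{lineBound} is strictly smaller than the one in Conjecture \ref{conj} whenever $\alpha/3 < s < \alpha$. For example, if $\alpha = 2$ and $s = 1$, then (iii) and the conjecture give $\tfrac{1}{2}$, while the sharp value is $\tfrac{1}{3}$. For $s \geq 2\alpha/3$, the bound \eqref{lineBound} is the same as the sharp bound for all projections in the plane \cite{RW}.
\end{remark}

Here is an informal description of the proof. Let $\mu$ be an $\alpha$-dimensional Frostman measure on $K$, and let $\nu$ be a $\beta$-dimensional Frostman measure on the exceptional set. Consider boxes of dimensions $\delta^{a} \times \delta^{b} \times \delta^{c}$, where $a \geq b \geq c$, with the shortest side parallel to $\gamma(\theta)$ and the middle one parallel to $\dot{\gamma}(\theta)$. Write the $\mu$-measure of a typical such box as $\delta^{h(a,b,c)}$. We know that $h(r,r,r) \geq \alpha r$, and we need lower bounds for $h(1,0,0)$ and $h(1,1,0)$.

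If $a - b > b - c$, then moving $\theta$ by $\delta^{a - b}$ only mixes the first two coordinates of the box. The planar theorem then gives $\partial_{1}h \geq \partial_{2}h + w(a - b)$, unless $\partial_{1}h = 1$ or $\partial_{2}h = 0$. Here $w(r)$ is the rate at which $\nu$ branches at scale $\delta^{r}$. A similar inequality relates $\partial_{2}h$ and $\partial_{3}h$ when $b - c > a - b$. If $h$ is linear and $w \equiv \beta$, this suggests that the worst gradient is $(\tfrac{\alpha}{3} + \beta,\tfrac{\alpha}{3},\tfrac{\alpha}{3} - \beta)$, as long as these numbers lie in $[0,1]$.

The difficulty is that $w$ is only known to satisfy $\int_{0}^{r} w \geq \beta r$, and may vanish at most scales. When $h$ is a sum of functions of one variable, the statement we need is a continuous relative of Mann's theorem on the density of sumsets \cite{Mann}. In general, the two local inequalities hold on complementary regions, so they cannot be applied one after the other. Theorem \ref{comparison} below shows that the linear prediction is correct nevertheless. Its proof takes an extremal counterexample and produces a worse one by multiplying $\beta$ and the comparison function by a factor slightly larger than $1$. This works except in one critical case, which is treated separately.

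Lipschitz branching functions in projection problems go back to T. Keleti and P. Shmerkin \cite{KS}, and they are central in \cite{OS,RW}. Submodular branching functions of several variables were used by A. Cohen, C. Pohoata and D. Zakharov \cite{CPZ}. Anisotropic boxes were combined with submodularity and projection theorems in the multislicing method of T. B\'enard and W. He \cite{BH}. A passage from regular to general configurations, by a different argument and under a local non-concentration hypothesis on the directions, is carried out in \cite{CSWZ}. The examples in Theorem \ref{sharp} are lattice constructions in the style of R. Kaufman and P. Mattila \cite{KM}.

\subsection{Further directions}
The proof uses that the set of directions is the same for all points of $K$, so it does not settle the Furstenberg version of Conjecture \ref{conj}, stated as \cite[Conjecture 1.5]{GHORT}. Nor does it estimate the set of $\theta$ for which $\rho_{\theta}(K)$ has zero length. For non-degenerate curves in $\R^{n}$, it is natural to expect an analogue of Theorem \ref{comparison} in $n$ variables, but our treatment of the critical case is specific to $n = 3$.

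\subsection{Notation}
We write $A \lesssim B$ if $A \leq CB$ for a constant $C$ which is independent of the small parameter under consideration. The standard basis of $\R^{3}$ is $\e_{1},\e_{2},\e_{3}$. For $x,y \in \R^{3}$, the inequality $x \leq y$, the minimum $x \wedge y$ and the maximum $x \vee y$ are understood coordinatewise. We write $r_{+} := \max\{r,0\}$. If $G \subset \R^{3} \times J$, then $G^{\theta} := \{z : (z,\theta) \in G\}$.

\section{The branching profile}

Let $\W := \{x \in [0,1]^{3} : x_{1} \geq x_{2} \geq x_{3}\}$. For $x = (a,b,c) \in \W$, write
\[ d_{1} := a - b, \qquad d_{2} := b - c, \qquad t = t(x) := \max\{d_{1},d_{2}\}. \]
We think of $t(x)$ as time. The set $\{d_{1} = d_{2}\}$ is the \emph{wall}.

\begin{definition}[Profiles]
Let $w \colon [0,1] \to [0,1]$ be a Borel function. A function $h \colon \W \to \R$ is a \emph{$w$-profile} if the following hold.
\begin{itemize}
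\item[(P1)] If $x \leq y$, then $0 \leq h(y) - h(x) \leq \sum_{j} (y_{j} - x_{j})$.
\item[(P2)] $h(x \wedge y) + h(x \vee y) \leq h(x) + h(y)$ for all $x,y \in \W$.
\item[(P3)] Let $i \in \{1,2\}$, and fix the coordinate other than $x_{i},x_{i + 1}$. For almost every $(x_{i},x_{i + 1})$ such that $d_{i} = t$, $w(t) > 0$ and $\partial_{i + 1}h(x) > 0$, we have
\[ \partial_{i}h(x) \geq \min\{1,\partial_{i + 1}h(x) + w(t)\}. \]
\end{itemize}
\end{definition}

By (P1), profiles are Lipschitz. By (P2), the increments of $h$ in one variable are non-increasing in the other two. For $\beta \in (0,1]$, define
\[ \bP(\beta) := \{p \in \W : p_{1} - p_{2} \leq \beta \text{ and } p_{2} - p_{3} \leq \beta\}. \]
The next result is the core of the paper. It is proved in Sections \ref{s:geom}--\ref{s:general}.

\begin{thm}[Comparison principle]\label{comparison}
Let $h$ be a $w$-profile, and assume that $\int_{0}^{r} w \geq \beta r$ for all $r \in [0,1]$, where $\beta \in (0,1]$. If $p \in \bP(\beta)$, then the minimum of $h(x) - p \cdot x$ over $\W$ is attained on the diagonal $\{(r,r,r) : r \in [0,1]\}$.
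\end{thm}

\subsection{The profile of a pair of measures}
Assume that $J$ is compact. Let $v_{1},v_{2},v_{3} \colon J \to S^{2}$ be an orthonormal $\mathcal{C}^{1}$-frame with
\begin{equation}\label{frenet}
\dot{v}_{1} = \omega_{1}v_{2}, \qquad \dot{v}_{2} = -\omega_{1}v_{1} + \omega_{2}v_{3}, \qquad \dot{v}_{3} = -\omega_{2}v_{2},
\end{equation}
where $\omega_{1},\omega_{2}$ are continuous and non-vanishing. By \eqref{curvature}, the frame $v_{1} = \gamma$, $v_{2} = \dot{\gamma}/|\dot{\gamma}|$, $v_{3} = v_{1} \times v_{2}$ is of this form. So is the reversed frame $(v_{3},v_{2},v_{1})$. From \eqref{frenet} we get
\begin{equation}\label{frameEst}
|v_{i}(\theta) \cdot v_{j}(\theta')| \lesssim |\theta - \theta'|^{|i - j|}, \qquad \partial_{\theta}[v_{i}(\theta) \cdot v_{i + 1}(\theta')] = \omega_{i}(\theta') + o(1),
\end{equation}
as $|\theta - \theta'| \to 0$. Given $\delta > 0$, define the boxes
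\[ Q_{\theta}(z;x) := \{z' \in \R^{3} : |v_{j}(\theta) \cdot (z' - z)| \leq \delta^{x_{j}} \text{ for } j = 1,2,3\}. \]
If $x \in \W$ and $|\theta - \theta'| \lesssim \delta^{t(x)}$, then \eqref{frameEst} shows that $Q_{\theta}(z;x)$ and $Q_{\theta'}(z;x)$ are \emph{comparable}: each lies in a bounded dilate of the other.

The only deep result we use is the following projection form of \cite[Theorem 4.1]{RW}.

\begin{thm}[Ren--Wang]\label{RW}
Let $\sigma \in (0,2]$, $\beta \in (0,1]$, $\epsilon > 0$ and $C \geq 1$. There is $\eta > 0$ such that the following holds for all small $\Delta > 0$. Let $\mu'$ and $\nu'$ be Borel measures on $[-C,C]^{2}$ and $[-C,C]$ which give every ball of radius $r \in [\Delta,1]$ measure at most $\Delta^{-\eta}r^{\sigma}$ and $\Delta^{-\eta}r^{\beta}$, respectively. If $G$ is compact and $(\mu' \times \nu')(G) \geq \Delta^{\eta}$, then for some $\xi$ it takes at least
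\[ \Delta^{\epsilon - \min\{\sigma,(\sigma + \beta)/2,1\}} \]
intervals of length $\Delta$ to cover $\{y_{1} + \xi y_{2} : (y,\xi) \in G\}$.
\end{thm}

In \cite{RW} the result is stated for points and tubes. To pass to the form above, choose in each $\Delta$-interval one slope $\xi$ whose section of $G$ has at least average measure, and pigeonhole the masses of the $\Delta$-squares and $\Delta$-intervals. This gives a $(\Delta,\sigma,\Delta^{-O(\eta)})$-set of points and a $(\Delta,\beta,\Delta^{-O(\eta)})$-set of slopes, with each point joined by $G$ to $M$ of the slopes, where $M$ is a $\Delta^{O(\eta)}$-fraction of their number. By \cite[Theorem 4.1]{RW}, these pairs determine at least $\Delta^{\epsilon/2 - \min\{\sigma,(\sigma + \beta)/2,1\}}M$ distinct $\Delta$-tubes. One then takes the most popular slope.

\begin{proposition}\label{construction}
Let $\mu$ and $\nu$ be Borel probability measures on $B(0,\tfrac{1}{2}) \subset \R^{3}$ and on $J$, with $\mu(B(z,r)) \lesssim r^{\alpha}$ and $\nu(B(\theta,r)) \lesssim r^{\beta}$. Assume that, along a sequence $\delta \to 0$, we are given Borel sets $G = G_{\delta}$ with $(\mu \times \nu)(G) \geq \delta^{o(1)}$. After passing to a subsequence, and to subsets which still have measure $\delta^{o(1)}$, there is a $w$-profile $h$ such that $h(r,r,r) \geq \alpha r$ and $\int_{0}^{r} w \geq \beta r$ for $r \in [0,1]$, and
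\begin{equation}\label{uniform}
\mu(Q_{\theta}(z;x)) = \delta^{h(x) + o(1)}
\end{equation}
uniformly for $(z,\theta) \in G$ and $x \in \W$.
\end{proposition}

\begin{proof}
Discard the pairs with $\mu(B(z,\delta^{2})) < \delta^{7}$ or $\nu(B(\theta,\delta^{2})) < \delta^{7}$; they have measure $O(\delta)$. Fix an integer $N$, and consider the numbers $\log_{\delta} \mu(Q_{\theta}(z;x))$ and $\log_{\delta} \nu(B(\theta,\delta^{r}))$, where $r$ and the coordinates of $x$ run over $N^{-1}\Z \cap [-1,2]$. They lie in $[0,7]$. So, on a compact subset of $G$ whose relative measure is bounded below in terms of $N$, they are within $1/N$ of constants $h_{\delta}(x)$ and $g_{\delta}(r)$. Replace $G$ by this subset, and let $N \to \infty$ slowly as $\delta \to 0$.

Pick $\theta$ with $\mu(G^{\theta}) \geq \delta^{o(1)}$. Let $\calP_{x}$ be the partition of $\R^{3}$ obtained by dividing each coordinate $v_{j}(\theta) \cdot z$ into dyadic intervals of length in $(\delta^{x_{j}}/2,\delta^{x_{j}}]$. For a grid point $x$, every cell meeting $G^{\theta}$ has $\mu$-measure at most $\delta^{h_{\delta}(x) - o(1)}$. There are at most $\delta^{-h_{\delta}(x) - o(1)}$ such cells, because their triples have bounded overlap and measure at least $\delta^{h_{\delta}(x) + o(1)}$. Hence the entropy of $\calP_{x}$ with respect to the normalised restriction $\mu|_{G^{\theta}}$, divided by $\log(1/\delta)$, is $h_{\delta}(x) + o(1)$.

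These normalised entropies satisfy (P1) up to an error $o(1)$. They also satisfy (P2), since $\calP_{x \vee y}$ is the common refinement of $\calP_{x}$ and $\calP_{y}$, and $\calP_{x \wedge y}$ is coarser than both. So a subsequence converges uniformly on $[-1,2]^{3}$ to a function $h$ satisfying (P1) and (P2). By monotonicity, \eqref{uniform} holds for all $x \in [-1,2]^{3}$. As $h$ is continuous, \eqref{uniform} also holds for bounded dilates of the boxes with $x \in \W$. In the same way, we find a non-decreasing $1$-Lipschitz function $g$ with $g(0) = 0$ and
\[ \nu(B(\theta,\delta^{r})) = \delta^{g(r) + o(1)}, \qquad (z,\theta) \in G. \]
Set $w := g'$. The lower bounds for $h(r,r,r)$ and $\int_{0}^{r} w$ follow from the hypotheses on $\mu$ and $\nu$.

It remains to check (P3). Let $x \in \W$ be a point with $1 > x_{i}$ and $t = d_{i} > d_{3 - i}$, at which $h$ is differentiable as a function of $(x_{i},x_{i + 1})$. Assume also that $g'(t) = w(t) > 0$, that $\partial_{i + 1}h(x) > 0$, and that $a > b > c$. Write $\sigma := \partial_{i}h(x) + \partial_{i + 1}h(x)$. Fix $\epsilon > 0$, let $\eta$ be given by Theorem \ref{RW} for the exponents $\sigma$ and $w(t)$, fix a small $\tau > 0$, and put $\Delta := \delta^{\tau}$.

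Divide $J$ into intervals $I$ of length comparable to $\delta^{t}$, and pick $\theta_{I} \in I$. For each $I$, tile $\R^{3}$ with translates $R$ of $Q_{\theta_{I}}(0;x)$. If $R \times I$ meets $G$, then a bounded enlargement of it has measure at least $\delta^{h(x) + g(t) + o(1)}$. The enlargements have bounded overlap, so for some pair $R,I$ the set $G' := G \cap (R \times I)$, with $R$ and $I$ taken closed, satisfies
\[ (\mu \times \nu)(G') \geq \delta^{h(x) + g(t) + o(1)}. \]
Let $z_{R}$ be the centre of $R$, and define
\[ \Psi_{j}(z) := \delta^{-x_{j}}v_{j}(\theta_{I}) \cdot (z - z_{R}), \qquad S(\theta) := \delta^{-t}v_{i}(\theta) \cdot v_{i + 1}(\theta_{I}). \]
By \eqref{frameEst}, $S$ is bounded on $I$ and $|S'| \sim \delta^{-t}$. Restrict $\delta^{-h(x)}\mu$ and $\delta^{-g(t)}\nu$ to the two coordinate projections of $G'$, and let $\mu'$ and $\nu'$ be their images under $(\Psi_{i},\Psi_{i + 1})$ and $S$.

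Let $r \in [0,\tau]$ and $x^{r} := x + r(\e_{i} + \e_{i + 1})$. Since $t(x^{r}) = t$, the part of $R$ which is mapped into a disc of radius $\delta^{r}$ lies in a bounded dilate of $Q_{\theta}(z;x^{r})$, for any of its points $z$ and any $\theta \in I$. So the disc has $\mu'$-measure at most $\delta^{h(x^{r}) - h(x) - o(1)}$. If $\tau$ is small, this is at most $\Delta^{-\eta}(\delta^{r})^{\sigma}$ by differentiability. Likewise, intervals of length $\delta^{r}$ have $\nu'$-measure at most $\Delta^{-\eta}(\delta^{r})^{w(t)}$. Thus Theorem \ref{RW} applies to the image of $G'$.

For $(z,\theta) \in R \times I$, expand $z - z_{R}$ in the frame at $\theta_{I}$ to get
\[ \delta^{-x_{i}}v_{i}(\theta) \cdot (z - z_{R}) = \Psi_{i}(z) + S(\theta)\Psi_{i + 1}(z) + O(\Delta). \]
Indeed, the remaining coordinate contributes $O(\delta^{d_{1} - d_{2}})$ if $i = 1$, and $O(\delta^{t})$ if $i = 2$. Now fix $\theta$, and take points $z_{1},\ldots,z_{n} \in (G')^{\theta}$ for which the numbers $v_{i}(\theta) \cdot z_{l}$ are $3\delta^{x_{i} + \tau}$-separated. The boxes $Q_{\theta}(z_{l};x + \tau\e_{i})$ are disjoint and lie in a bounded dilate of $Q_{\theta}(z_{1};x)$. By \eqref{uniform},
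\[ n \leq \delta^{h(x) - h(x + \tau\e_{i}) - o(1)} \leq \Delta^{-\partial_{i}h(x) - \epsilon}. \]
Comparing with Theorem \ref{RW} and letting $\epsilon \to 0$, we get $\partial_{i}h(x) \geq \min\{\sigma,(\sigma + w(t))/2,1\}$. Since $\partial_{i}h(x) < \sigma$, this is (P3).
\end{proof}

\section{Geometric lemmas}\label{s:geom}

In Sections \ref{s:geom}--\ref{s:general}, $h$ is a fixed $w$-profile. Given $p \in \W$, we write
\[ F(x) := h(x) - p \cdot x. \]
This function also satisfies (P2).

\subsection{Duality}
Define $x^{*} := (1 - x_{3},1 - x_{2},1 - x_{1})$ and $h^{*}(x) := h(x^{*}) + x_{1} + x_{2} + x_{3}$. Then $\partial_{j}h^{*}(x) = 1 - \partial_{4 - j}h(x^{*})$, and it follows that $h^{*}$ is a $w$-profile. Moreover, $p^{*} \in \bP(\beta)$ if and only if $p \in \bP(\beta)$, and $h^{*}(x) - p^{*} \cdot x$ differs from $F(x^{*})$ by a constant. The map $x \mapsto x^{*}$ exchanges $d_{1}$ with $d_{2}$, and $\wedge$ with $\vee$. So every statement below has a \emph{dual}, obtained by applying it to $h^{*}$.

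\subsection{Growth along segments}
For $j \in \{2,3\}$ and $q \geq 0$, let $A_{j}(q)$ be the closure of the set of those $x \in \W$ with $x_{j} < x_{j - 1}$ for which
\begin{equation}\label{active}
h(x + r\e_{j}) > h(x) + qr \quad \text{for all small } r > 0.
\end{equation}
By (P2), a point of $A_{j}(q)$ stays in $A_{j}(q)$ when its other two coordinates are decreased. For $\xi \geq 0$, write $[\xi]_{q} := \min\{1,q + \xi\}$ if $\xi > 0$, and $[0]_{q} := 0$.

\begin{lemma}\label{lines}
Let $x \in \W$, $t = t(x)$ and $0 < \tau \leq t$.
\begin{itemize}
\item[(1)] Let $x \in A_{i + 1}(q)$ and $x' = x - \tau\e_{i}$. If $d_{i} \geq d_{3 - i}$ on the segment $[x',x]$, then
\[ h(x) - h(x') \geq \int_{t - \tau}^{t} [w]_{q}. \]
\item[(2)] Let $x \in A_{3}(q)$ lie on the wall, and let $x' = x - \tau(2,1,0)$. Then
\[ h(x) - h(x') \geq \int_{t - \tau}^{t} \big(2[2w]_{q} + [w]_{q}\big) \quad \text{and} \quad h(x' + 2\tau\e_{1}) - h(x') \geq 2\int_{t - \tau}^{t} [2w]_{q}. \]
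\end{itemize}
\end{lemma}

\begin{proof}
(1) By continuity, we may assume that $x$ satisfies \eqref{active} with $j = i + 1$. Then the set of $r$ with $\partial_{j}h(x + r\e_{j}) > q$ has positive measure in every interval $(0,\epsilon)$. For such $r$, (P2) gives $\partial_{j}h > q$ on the segment $[x',x] + r\e_{j}$, wherever the derivative exists. All but a length $O(r)$ of this segment lies in $\{d_{i} > d_{3 - i}\}$. By Fubini's theorem, we can choose $r$ so that (P3) holds almost everywhere on that part. Integrate, and let $r \to 0$.

(2) Fix $[r_{1},r_{2}] \subset (t - \tau,t)$ and a small $\epsilon_{0} > 0$. As in (1), there is a set of positive measure of numbers $c' \in [c - \epsilon_{0},c + \epsilon_{0}]$ such that $\partial_{3}h(a',b',c') > q$ whenever $a' \leq a - \epsilon_{0}$, $b' \leq b - \epsilon_{0}$, and the derivative exists. For such $c'$ and $0 < \epsilon < \epsilon_{0}$, consider the segments
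\[ L_{-}(r) := (c' + \epsilon + 2r,c' + \epsilon + r,c'), \qquad L_{+}(r) := L_{-}(r) + 2\epsilon\e_{3}, \qquad r \in [r_{1},r_{2}]. \]
They lie on opposite sides of the wall: $d_{2} = r + \epsilon > d_{1}$ on $L_{-}$, and $d_{1} = r > d_{2}$ on $L_{+}$. By Fubini's theorem, we can choose $(c',\epsilon)$ so that $h$ is differentiable and (P3) holds at almost every point of both.

Write $\partial_{j}^{\pm}(r) := \partial_{j}h(L_{\pm}(r))$. By (P2), $\partial_{j}^{+} \leq \partial_{j}^{-}$ for $j = 1,2$. The function $h \circ L_{-} - h \circ L_{+}$ takes values in $[-2\epsilon,0]$, and its derivative is $2(\partial_{1}^{-} - \partial_{1}^{+}) + (\partial_{2}^{-} - \partial_{2}^{+})$. Hence $\int |\partial_{2}^{-} - \partial_{2}^{+}| \leq 2\epsilon$. Let $\epsilon_{0} \to 0$ so fast that $\partial_{2}^{-} - \partial_{2}^{+} \to 0$ and $w(\cdot + \epsilon) \to w$ almost everywhere. Applying (P3) first on $L_{-}$ and then on $L_{+}$, we obtain
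\[ \liminf \partial_{2}^{+} \geq [w]_{q} \quad \text{and} \quad \liminf \partial_{1}^{+} \geq [2w]_{q} \]
almost everywhere. The first claim follows by integrating along $L_{+}$, using Fatou's lemma, and letting $[r_{1},r_{2}]$ exhaust $(t - \tau,t)$. The second follows in the same way, since (P2) gives
\[ h(L_{-}(r_{1}) + 2(r_{2} - r_{1})\e_{1}) - h(L_{-}(r_{1})) \geq 2\int_{r_{1}}^{r_{2}} \partial_{1}^{+}. \qedhere \]
\end{proof}

\subsection{Bases}
We will compare $F(x)$ with the values of $F$ at an earlier time $u \in [0,1]$. For $x = (a,b,c) \in \W$, put $m_{-} := \min\{b,c + u\}$, $m_{+} := \max\{b,a - u\}$, and
\[ Y(m) := (\min\{a,m + u\},\, m,\, \max\{c,m - u\}). \]
The \emph{base} of $x$ at time $u$ is the polygonal arc $B_{u}(x) := Y([m_{-},m_{+}])$. Its endpoints $y_{\pm} := Y(m_{\pm})$ satisfy $y_{-} \leq x \leq y_{+}$. We also write
\[ \ell = \ell_{u}(x) := m_{+} - m_{-} = (d_{1} - u)_{+} + (d_{2} - u)_{+}, \qquad T = T_{u}(x) := (t(x) - u)_{+} \leq \ell. \]
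If $t(x) \leq u$, then $B_{u}(x) = \{x\}$. The base at time $0$ is a piece of the diagonal. All these notions respect duality. Write $y \preceq x$ if $B_{u}(y) \subset B_{u}(x)$ and $t(y) \leq t(x)$.

\begin{lemma}\label{bases}
Let $x \in \W$ and $u \leq v \leq t(x)$.
\begin{itemize}
\item[(1)] If $y \in B_{v}(x)$, then $t(y) \leq v$ and $y \preceq x$, and $B_{u}(y)$ lies within distance $O(v - u)$ of $y$.
\item[(2)] If $y = Y(m) \in B_{u}(x)$, then $x \wedge y \preceq x$ and $x \vee y \preceq x$. Their bases are $Y([m_{-},m])$ and $Y([m,m_{+}])$, respectively.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Write $y = (\min\{a,m + v\},m,\max\{c,m - v\})$. The parameters $m'$ of $B_{u}(y)$ lie in $[m_{-},m_{+}]$ and satisfy $|m' - m| \leq v - u$. Hence $\min\{y_{1},m' + u\} = \min\{a,m' + u\}$ and $\max\{y_{3},m' - u\} = \max\{c,m' - u\}$, which gives the claims.

(2) By duality, assume that $m \geq b$. Then $x \wedge y = (\min\{a,m + u\},b,c)$ and $x \vee y = (a,m,\max\{c,m - u\})$, and the bases are read off from the definition. Finally, $t(x \wedge y)$ and $t(x \vee y)$ are at most $\max\{t(x),t(y)\} = t(x)$.
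\end{proof}

For $0 \leq r \leq t(x)$, let $x(r)$ be the lower endpoint of $B_{r}(x)$:
\[ x(r) := (\min\{a,b + r,c + 2r\},\, \min\{b,c + r\},\, c). \]
Then $t(x(r)) = r$ and $x(u) = y_{-}$. The velocity $\dot{x}(r)$ is $\e_{1}$ where $d_{1} > d_{2}$, it is $\e_{2}$ where $d_{2} > d_{1}$, and it is $(2,1,0)$ on the wall. So this path consists of the segments in Lemma \ref{lines}.

\begin{definition}
Given $u$ and $p$, a point $x$ is \emph{reduced} if $x \in A_{3}(p_{3})$ in case $d_{2} > u$, and $x \in A_{2}(p_{2})$ in case $d_{1} > \max\{d_{2},u\}$.
\end{definition}

\begin{lemma}\label{reduced}
Fix $u \in [0,1]$, $\beta \in (0,1]$ and $p \in \bP(\beta)$.
\begin{itemize}
\item[(1)] If $x$ is not reduced, then there is $y \preceq x$ with $F(y) \leq F(x)$ and with strictly smaller $\ell$ or $T$. Consequently, for every $x$, the minimum of $F$ on $\{y : y \preceq x\}$ is attained at a point $y$ such that $y$ is reduced, and $y^{*}$ is reduced for $h^{*}$ and $p^{*}$.
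\item[(2)] If $x$ is reduced and $u \leq r \leq t = t(x)$, then
\begin{equation}\label{descent}
F(x) - F(x(r)) \geq \int_{r}^{t} \sum_{j = 1}^{2} \dot{x}_{j}(r')\,\psi_{j}(w(r')) \dd r',
\end{equation}
where $\psi_{j}(\xi) := \min\{1 - p_{j},\xi - \beta\}$ for $\xi \geq \beta$, and $\psi_{j}(\xi) := -(1 - \xi/\beta)p_{j}$ for $\xi \leq \beta$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) If $x \notin A_{j}(p_{j})$, then $F(x + r\e_{j}) \leq F(x)$ for some arbitrarily small $r > 0$. If $j = 3$ and $d_{2} > u$, this move shortens the base and does not increase $t$. If $j = 2$ and $d_{1} > \max\{d_{2},u\}$, it decreases $t$ and does not enlarge the base. For the second claim, note that $\{y : y \preceq x\}$ is compact, and take a minimiser for which $\ell + T$ is least.

(2) Since $p \in \bP(\beta)$, we have $[\xi]_{p_{j + 1}} \geq p_{j} + \psi_{j}(\xi)$ and $[2\xi]_{p_{3}} \geq p_{1} + \psi_{1}(\xi)$. Now apply Lemma \ref{lines} to the segments of the path.
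\end{proof}

\section{A comparison principle for short times}\label{s:short}

We first discard the times at which $w$ is irregular. Fix $\eta \in (0,\tfrac{1}{2})$. By the theorems of Lebesgue and Egorov, there is a compact set $\Sigma \subset \{r \in (0,1) : w(r) > \eta\}$ such that $\{w > \eta\} \setminus \Sigma$ has measure at most $\eta$, and
\begin{equation}\label{lebesgue}
\lim_{\tau \to 0} \, \sup_{r \in \Sigma} \frac{1}{\tau}\int_{r - \tau}^{r + \tau} |w - w(r)| = 0.
\end{equation}
Define
\[ \bar{g}(r) := \int_{0}^{r} (w - \eta)\mathbf{1}_{\Sigma} \geq \int_{0}^{r} w - 2\eta \quad \text{and} \quad w_{0} := w\mathbf{1}_{\Sigma}. \]
For \emph{every} $t \in (0,1]$ and small $\tau > 0$, we have
\begin{equation}\label{w0}
\int_{t - \tau}^{t} \big[(w_{0}(t) - w)_{+} + (\bar{g}' - w_{0}(t))_{+}\big] = o(\tau), \qquad \bar{g}(t) - \bar{g}(t - \tau) \leq w_{0}(t)\tau.
\end{equation}
For $t \in \Sigma$ this follows from \eqref{lebesgue}, and for $t \notin \Sigma$ it holds because $\bar{g}$ is constant near $t$.

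\begin{definition}[Admissible tuples]
A tuple $(u,x,\beta,p)$ is \emph{admissible} if $u \in [0,1]$, $x \in \W$, $\beta \in [\eta,1]$, $p \in \bP(\beta)$, and
\[ \chi(r) := \bar{g}(r) - \bar{g}(u) - \beta(r - u) \geq 0, \qquad u \leq r \leq t(x). \]
Its \emph{defect} is $D := \min_{B_{u}(x)} F - F(x)$.
\end{definition}

The admissible tuples form a compact set, on which $D$ is continuous. An admissible tuple stays admissible if $x$ is replaced by any $y \preceq x$. If $t(x) > u$, then admissibility and \eqref{lebesgue} force
\begin{equation}\label{start}
u \in \Sigma \quad \text{and} \quad \beta + \eta \leq w(u) \leq 1.
\end{equation}
Our goal is to show that $D \leq 0$ for all admissible tuples.

\begin{lemma}\label{short}
There is $\tau_{*} > 0$ such that $D \leq 0$ for every admissible tuple with $T \leq \tau_{*}$.
\end{lemma}

\begin{proof}
Let $y \preceq x$ be the minimiser from Lemma \ref{reduced}(1). If $t(y) \leq u$, then $y \in B_{u}(x)$ and we are done. Otherwise, choose $j$ with $d_{j}(y) = t(y)$. By \eqref{start}, $p_{j} + (1 - p_{j + 1}) \leq 2 - \eta$, so by duality we may assume that $p_{j} \leq 1 - \eta/2$.

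Apply \eqref{descent} to $y$, with $r = u$. The $j$th coordinate of the velocity is at least $1$ along the whole path. So the integrand is at least $\eta/2$ when $w \geq \beta + \eta/2$, and it is always at least $-3$. By \eqref{lebesgue} and \eqref{start}, the set where $w < \beta + \eta/2$ has relative measure at most $\eta/10$ in $[u,t(y)]$ if $\tau_{*}$ is small. Hence $F(y) > F(y(u))$, contrary to the choice of $y$.
\end{proof}

The next lemma estimates the cost of removing a short piece from the upper end of the base.

\begin{lemma}\label{trim}
Let $(u,x,\beta,p)$ be admissible with $\ell > 0$, and let $\sigma$ be the left derivative of $m \mapsto p \cdot Y(m)$ at $m_{+}$. Assume that
\[ L := \liminf_{\tau \searrow 0} \frac{F(Y(m_{+} - \tau)) - F(y_{+})}{\tau} > 0. \]
Then $\lambda := L/\sigma \in (0,1]$. Let $\tau \to 0$ along a sequence realising the lower limit, and write $y := Y(m_{+} - \tau)$. Then
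\[ F(x' \wedge y) \leq F(x') + \lambda p \cdot (x' - x' \wedge y) + o(\tau), \]
uniformly for all $x' \preceq x$ with $y \in B_{u}(x')$.
\end{lemma}

\begin{proof}
We have $L \leq \sigma$ since $h$ is non-decreasing. Let $\tilde{F}(x) := F(x) + \lambda p \cdot x$. This is the function associated with $(1 - \lambda)p \in \bP(\beta)$. By the choice of $\tau$, we have $\tilde{F}(y) = \tilde{F}(y_{+}) + o(\tau)$, and $\tilde{F} \geq \tilde{F}(y_{+}) - o(\tau)$ on $Y([m_{+} - \tau,m_{+}])$. This arc contains the base of $x' \vee y$. So Lemma \ref{short} gives $\tilde{F}(x' \vee y) \geq \tilde{F}(y) - o(\tau)$, and then (P2) gives $\tilde{F}(x' \wedge y) \leq \tilde{F}(x') + o(\tau)$.
\end{proof}

\section{The comparison principle in the critical case}\label{s:critical}

When $p_{1} = 1$ and $p_{3} = 0$, neither $p$ nor $p^{*}$ can be multiplied by a factor larger than $1$ without leaving $\W$. In this case we prove a stronger inequality, which keeps track of the surplus $\chi$.

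\begin{proposition}\label{critical}
Every admissible tuple with $p_{1} = 1$ and $p_{3} = 0$ has $D \leq 0$.
\end{proposition}

\begin{proof}
Fix $u$, $\beta$, $p = (1,p_{2},0)$ and $t_{0} > u$ such that $\chi \geq 0$ on $[u,t_{0}]$. We only consider points with $t(x) \leq t_{0}$. Note that
\begin{equation}\label{half}
\beta \geq \max\{p_{2},1 - p_{2}\} \geq \tfrac{1}{2}.
\end{equation}
Let
\[ \calA := \{x \in A_{3}(0) : u \leq d_{2} = t(x) \leq t_{0}\}. \]
Let $\calA^{*}$ consist of those $x$ for which $x^{*}$ lies in the corresponding set for $h^{*}$. A point of $\calA$ stays in $\calA$ when $a$ and $b$ are decreased, as long as $d_{2} \geq \max\{d_{1},u\}$. Dually, a point of $\calA^{*}$ stays in $\calA^{*}$ when $b$ and $c$ are increased, as long as $d_{1} \geq \max\{d_{2},u\}$. Write
\[ M(x) := \min_{B_{u}(x)} F \quad \text{and} \quad H(x) := F(x) - \chi(t(x)). \]
Since $w \geq \bar{g}'$ and $p_{2} \leq \beta$, Lemma \ref{lines}(1) gives
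\begin{equation}\label{monotone}
H(x - \tau\e_{2}) \leq H(x) \quad \text{whenever } \tau \geq 0 \text{ and } x,\, x - \tau\e_{2} \in \calA.
\end{equation}

We will show that $H \geq M$ on $\calA \cup \calA^{*}$. Put $f(m) := F(m + u,m,m - u)$ for $m \in [u,1 - u]$. Let $N$ be the null set consisting of the two endpoints and the points where $f$ is not differentiable. Choose open sets $U_{n} \supset N$ of measure at most $2^{-n}$, and define $\varphi(m) := m + \sum_{n} |U_{n} \cap [0,m]|$. Then $\varphi$ is continuous and increasing, and $\varphi' = +\infty$ at every point of $N \cap (0,1)$. Set
\[ \Phi(x) := \ell^{2} + \varphi(m_{+}) - \varphi(m_{-}) \geq \ell, \]
and let $\Lambda \in [0,\infty]$ be the least constant such that $H \geq M - \Lambda\Phi$ on $\calA \cup \calA^{*}$. (Points of $\calA \cup \calA^{*}$ with $\ell = 0$ satisfy $H = M$.)

If $x \in \calA$, then Lemma \ref{lines} along the path $x(r)$ gives
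\[ F(x) - F(x(u)) \geq \int_{u}^{t} (w - p_{2}) - 2\int_{u}^{t} (1 - 2w)_{+} \geq \chi(t) - o(t - u) \]
as $t \to u$, because $w(u) \geq \tfrac{1}{2}$. The dual estimate holds on $\calA^{*}$. So $\Lambda$ is finite, and if $\Lambda > 0$, then equality $H = M - \Lambda\Phi$ is attained at a point with $\ell > 0$. Moreover, the minimiser in Lemma \ref{reduced}(1) either lies on the base or belongs to $\calA \cup \calA^{*}$. Since $\chi \geq 0$, it follows that
\begin{equation}\label{allPoints}
F(x) \geq M(x) - \Lambda\Phi(x) \quad \text{whenever } t(x) \leq t_{0}.
\end{equation}
It therefore suffices to prove that $\Lambda = 0$.

Assume that $\Lambda > 0$, and let $x$ be an extremal point with $\ell > 0$. By duality, we may assume that $x \in \calA$. Decrease $b$ until $d_{2} = \max\{d_{1},u\}$. By \eqref{monotone}, this does not increase $H$, and it does not enlarge the base. We cannot end on the base, where $H \geq M(x)$. So we may assume that $x$ lies on the wall and $t = t(x) > u$. Subtracting a constant from $h$, we arrange that $M(x) = 0$. Then
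\begin{equation}\label{extremal}
H(x') - M(x') \geq H(x) + \Lambda(\Phi(x) - \Phi(x')), \qquad x' \in \calA \cup \calA^{*}.
\end{equation}

\emph{Step 1: we have $x(r) \in \calA^{*}$ for some $r < t$ arbitrarily close to $t$.} If $u < r < t$ and $x(r) \notin \calA^{*}$, then $h(x(r) - \zeta\e_{1}) = h(x(r)) - \zeta$ for all small $\zeta > 0$. Thus $H(x(r) - \zeta\e_{1}) = H(x(r))$, and \eqref{monotone} gives $H(x(r - \zeta/2)) \leq H(x(r))$. If this held for all $r$ near $t$, then the continuous function $r \mapsto H(x(r))$ would be non-decreasing near $t$. This contradicts \eqref{extremal}, since $x(r) \in \calA$ and $M(x(r)) \geq 0$.

In particular, $x \in \calA \cap \calA^{*}$. So the dual of Step 1 holds as well, and we are still free to use duality.

\emph{Step 2: the shape of $f$ on the base.} Let $m \in (m_{-},m_{+})$ and $y := Y(m)$, so that $F(y) = f(m)$. If $m \leq b$, then $x \vee y \in \calA^{*}$, and if $m \geq b$, then $x \wedge y \in \calA$. In both cases the point in question has time $t$. Apply the definition of $\Lambda$ to this point and \eqref{allPoints} to the other one. With (P2) and Lemma \ref{bases}(2), we get
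\[ f(m) \geq \min_{[m_{-},m]} f + \min_{[m,m_{+}]} f + 2\Lambda(m - m_{-})(m_{+} - m). \]
Both minima are non-negative. So the minimum of $f$ over any interval $[m,m_{+}]$ is attained only at $m_{+}$, and similarly at the other end. Since $M(x) = 0$, this gives $f(m_{\pm}) = 0$.

For small $\xi > 0$, we have $x + \xi\e_{3} \in \calA^{*}$ and $H(x + \xi\e_{3}) \leq H(x) + \xi$. By \eqref{extremal}, $\Lambda(\varphi(m_{-} + \xi) - \varphi(m_{-})) \leq \xi$, so $m_{-} \notin N$. Dually, $m_{+} \notin N$. Hence the derivatives
\[ L_{-} := f'(m_{-}) > 0 \quad \text{and} \quad L_{+} := -f'(m_{+}) > 0 \]
exist. By duality, we may assume that $L_{-} \geq L_{+}$.

\emph{Step 3: a better competitor.} Abbreviate $w_{0} := w_{0}(t)$. If $w_{0} \geq \tfrac{1}{2}$, then Lemma \ref{lines}(2) and \eqref{w0} give $H(x(t - \tau)) \leq H(x) + o(\tau)$, which contradicts \eqref{extremal}. So $w_{0} < \tfrac{1}{2}$.

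By Step 1, we can let $\zeta \to 0$ along a sequence with $x(t - \zeta/2) \in \calA^{*}$. Put $\xi := \zeta L_{+}/L_{-} \leq \zeta$, and define
\[ x' = (a',b',c') := x(t - \tfrac{\zeta}{2}) + \tfrac{\xi}{2}(0,1,2) = (a - \zeta,\, b - \tfrac{\zeta - \xi}{2},\, c + \xi). \]
This point lies on the wall and belongs to $\calA^{*}$. Its time is $t' = t - (\zeta + \xi)/2$, and its base is $Y([m_{-} + \xi,m_{+} - \zeta])$. By Step 2,
\begin{equation}\label{gain}
M(x') \geq L_{+}\zeta - o(\zeta).
\end{equation}
We pass from $x$ to $x'$ one coordinate at a time. First, \eqref{monotone} and Lemma \ref{trim}, with $\sigma = 1 + p_{2}$, give
\begin{equation}\label{cost1}
H(a',b',c) \leq H(a',b,c) \leq H(x) + \frac{L_{+}\zeta}{1 + p_{2}} + o(\zeta).
\end{equation}
Next, let $\Gamma := h(x') - h(a',b',c) = F(x') - F(a',b',c)$. We have two bounds:
\begin{equation}\label{cost2}
\Gamma \leq \frac{L_{-}\xi}{2 - p_{2}} + o(\zeta), \qquad \Gamma \leq 2\int_{t'}^{t' + \xi/2} (1 - 2w)_{+} \leq (1 - 2w_{0})\xi + o(\zeta).
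\end{equation}
The first is the dual of Lemma \ref{trim}. The second is the dual of the last inequality in Lemma \ref{lines}(2), applied at $x(t - \zeta/2) \in \calA^{*}$. By \eqref{w0}, \eqref{half} and the second bound,
\[ \chi(t' + \xi) - \chi(t') \leq (w_{0} - \beta)\xi + o(\zeta) \leq -\beta(1 - 2w_{0})\xi + o(\zeta) \leq -\beta\Gamma + o(\zeta). \]
The point $(a',b',c)$ has time $t' + \xi$. So \eqref{cost1} and the first bound in \eqref{cost2} yield
\begin{align*}
H(x') & = H(a',b',c) + \Gamma + \chi(t' + \xi) - \chi(t')\\
& \leq H(x) + \Big(\frac{1}{1 + p_{2}} + \frac{1 - \beta}{2 - p_{2}}\Big)L_{+}\zeta + o(\zeta).
\end{align*}
With $q := \min\{p_{2},1 - p_{2}\}$, \eqref{half} gives $\frac{1 - \beta}{2 - p_{2}} \leq \frac{q}{1 + q} \leq \frac{p_{2}}{1 + p_{2}}$. So the bracket is at most $1$, and by \eqref{gain} we have $H(x') - M(x') \leq H(x) + o(\zeta)$. This contradicts \eqref{extremal}, since $\Phi(x) - \Phi(x') \geq \zeta$.
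\end{proof}

\section{The comparison principle in the general case}\label{s:general}

\begin{proposition}\label{general}
Every admissible tuple has $D \leq 0$.
\end{proposition}

\begin{proof}
Assume the contrary. By Lemma \ref{short} and compactness, there is $\Lambda > 0$ such that
\begin{equation}\label{hyp}
D \leq \Lambda\ell^{2}T \quad \text{for all admissible tuples,}
\end{equation}
with equality for some tuple $(u,x,\beta,p)$ with $T > 0$. We fix this tuple, and from now on $t,\ell,T,\chi,Y,m_{\pm},y_{\pm}$ refer to it. By Proposition \ref{critical}, either $p_{1} < 1$ or $p_{3} > 0$. By duality, we may assume that $p_{1} < 1$. Subtracting a constant from $h$, we arrange that
\begin{equation}\label{normal}
\min_{B_{u}(x)} F = 0 \quad \text{and} \quad F(x) = -\Lambda\ell^{2}T.
\end{equation}
By Lemma \ref{reduced}(1) and \eqref{hyp}, the point $x$ is reduced.

\emph{Step 1: there are no interior contacts.} Apply \eqref{hyp} to $x \wedge Y(m)$ and $x \vee Y(m)$. By (P2) and Lemma \ref{bases}(2), we find that
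\begin{equation}\label{strictF}
F(Y(m)) \geq 2\Lambda T(m - m_{-})(m_{+} - m), \qquad m_{-} \leq m \leq m_{+}.
\end{equation}
We also claim that
\begin{equation}\label{strictChi}
\chi(v) > 0, \qquad u < v < t.
\end{equation}
If $\chi(v) = 0$, then $(v,x,\beta,p)$ is admissible, so there is $y \in B_{v}(x)$ with $F(x) \geq F(y) - \Lambda\ell_{v}(x)^{2}(t - v)$. By Lemma \ref{bases}(1) and \eqref{hyp}, $F(y) \geq -\Lambda\ell^{2}(v - u)$. Since $\ell_{v}(x) < \ell$, this contradicts \eqref{normal}.

\emph{Step 2: two ways to move $x$.} Let $\lambda_{0} := (1 - w_{0}(t)/\beta)_{+}$. By \eqref{descent} and \eqref{w0}, every reduced point $\tilde{x}$ with $t(\tilde{x}) = t$ satisfies
\begin{equation}\label{timeMove}
F(\tilde{x}(t - \tau)) \leq F(\tilde{x}) + \lambda_{0}\,p \cdot (\tilde{x} - \tilde{x}(t - \tau)) + o(\tau),
\end{equation}
uniformly in $\tilde{x}$. On the other hand, $F(x(t - \tau)) \geq -\Lambda\ell^{2}(T - \tau)$ by \eqref{hyp}. Hence $\lambda_{0} > 0$. For a small parameter $\kappa > 0$, define
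\[ \tau_{0} := \frac{\kappa T}{\lambda_{0}} \quad \text{and} \quad x^{0} := x(t - \tau_{0}). \]
If $F(y_{+}) > 0$, we set $x' := x^{0}$. If $F(y_{+}) = 0$, then Lemma \ref{trim} applies by \eqref{strictF}. Let $\lambda$ and $\sigma$ be as in that lemma, put $V := p \cdot (y_{+} - y_{-}) > 0$, and define
\[ \tau_{1} := \frac{\kappa V}{\lambda\sigma}, \qquad x^{1} := x \wedge Y(m_{+} - \tau_{1}), \qquad x' := x^{0} \wedge x^{1}. \]
In this case, we let $\kappa \to 0$ so that $\tau_{1}$ runs through the sequence in Lemma \ref{trim}.

In both cases $x' \preceq x^{0} \preceq x$, so $t(x') \leq t - \tau_{0}$. In the second case, we also have
\begin{equation}\label{shortBase}
B_{u}(x') \subset Y([m_{-},m_{+} - \tau_{1}]).
\end{equation}
To see this, note that $x' = x^{0} \wedge Y(m_{+} - \tau_{1})$, and that the base of $x^{0}$ is an initial subarc of $B_{u}(x)$. If this subarc contains $Y(m_{+} - \tau_{1})$, apply Lemma \ref{bases}(2). Otherwise $x' = x^{0}$.

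\emph{Step 3: the cost of the move.} We claim that
\begin{equation}\label{cost}
F(x') \leq F(x) + \kappa\, p \cdot (x - y_{-}) + o(\kappa).
\end{equation}
The vector $x - x^{0}$ is $\tau_{0}\e_{1}$, $\tau_{0}\e_{2}$ or $\tau_{0}(2,1,0)$, according as $d_{1} > d_{2}$, $d_{1} < d_{2}$ or $d_{1} = d_{2}$. The vector $x - x^{1}$ is $\tau_{1}\e_{1}$, $\tau_{1}(1,1,0)$ or $\tau_{1}\e_{2}$, according as $d_{1} > u$, $d_{1} = u$ or $d_{1} < u$. There are three cases.

(a) $x' = x^{0}$. The form of the path $x(r)$ shows that $(T/\tau_{0})(x - x^{0}) \leq x - x(u) = x - y_{-}$. So \eqref{cost} follows from \eqref{timeMove}.

(b) $x' = x^{1}$. By Lemma \ref{trim}, it suffices to show that $\lambda p \cdot (x - x^{1}) \leq \kappa p \cdot (x - y_{-})$. If $d_{1} > u$, then $p \cdot Y$ is convex on $[m_{-},m_{+}]$, so $V \leq \sigma\ell$. Also, the first coordinate of $x - y_{-}$ is $\ell$. Hence
\[ \lambda p \cdot (x - x^{1}) = \kappa p_{1}V/\sigma \leq \kappa p_{1}\ell \leq \kappa p \cdot (x - y_{-}). \]
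If $d_{1} \leq u$, then $p \cdot Y$ is concave, so $V \geq \sigma\ell$. Also, $y_{+} - x = \ell\e_{3}$. Hence
\[ \lambda p \cdot (x - x^{1}) = \lambda(\sigma - p_{3})\tau_{1} = \kappa V(1 - p_{3}/\sigma) \leq \kappa(V - p_{3}\ell) = \kappa p \cdot (x - y_{-}). \]

(c) Neither $x^{0} \leq x^{1}$ nor $x^{1} \leq x^{0}$. The lists above show that $d_{2} = t$, $d_{1} \geq u$, and $x' = x - (\tau_{1},\tau_{0},0)$. In this case $p \cdot Y$ is affine, so $V = \sigma\ell$, and $x - y_{-} = (\ell,T,0)$.

If $d_{1} > u$, then $x^{1} = x - \tau_{1}\e_{1}$ is reduced and has time $t$. Moreover $x' = x^{1}(t - \tau_{0})$; on the wall this uses $\tau_{1} > 2\tau_{0}$, which holds in case (c). We apply Lemma \ref{trim} to $x$, and then \eqref{timeMove} to $x^{1}$. If $d_{1} = u$, then $x^{0}$ has the same base as $x$. We apply \eqref{timeMove} to $x$, and then Lemma \ref{trim} to $x^{0}$. Either way,
\[ F(x') - F(x) \leq \lambda p_{1}\tau_{1} + \lambda_{0}p_{2}\tau_{0} + o(\kappa) = \kappa(p_{1}\ell + p_{2}T) + o(\kappa). \]
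This proves \eqref{cost}.

\emph{Step 4: the gain from dilating $\beta$ and $p$.} We claim that, along a subsequence,
\begin{equation}\label{dilation}
F(x') \geq \kappa\, p \cdot (x - y_{-}) - \Lambda\ell^{2}(T - \tau_{0}) - o(\kappa).
\end{equation}
Consider the function $\chi(r) - \kappa\beta(r - u)$ on $[u,t - \tau_{0}]$. It vanishes at $u$. By \eqref{w0}, there is $\epsilon > 0$, independent of $\kappa$, such that
\[ \chi(t - \tau) \geq \beta\lambda_{0}\tau \geq \kappa\beta T, \qquad \tau_{0} \leq \tau \leq \epsilon. \]
So the function is positive on $[t - \epsilon,t - \tau_{0}]$. By \eqref{strictChi}, its minimum is therefore attained at a point $u'$ which tends to $u$ as $\kappa \to 0$. Since $p_{1} < 1$ and $\beta \leq 1 - \eta$, the tuple
\[ (u',\, x',\, (1 + \kappa)\beta,\, (1 + \kappa)p) \]
is admissible. By \eqref{hyp}, there is $y' \in B_{u'}(x')$ with
\[ F(x') \geq F(y') + \kappa p \cdot (x' - y') - \Lambda\ell^{2}(T - \tau_{0}). \]
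Lemma \ref{short}, applied to $(u,y',\beta,p)$, gives $y \in B_{u}(y') \subset B_{u}(x')$ with $F(y) \leq F(y')$. Both $|y - y'|$ and $|x - x'|$ tend to $0$. So \eqref{dilation} will follow from
\begin{equation}\label{lastStep}
F(y) \geq \kappa p \cdot (y - y_{-}) - o(\kappa).
\end{equation}
Pass to a subsequence along which $y \to y_{\infty} \in B_{u}(x)$. If $y_{\infty} = y_{-}$ or $F(y_{\infty}) > 0$, then \eqref{lastStep} is clear. Otherwise, \eqref{strictF} shows that $y_{\infty} = y_{+}$ and $F(y_{+}) = 0$. By \eqref{shortBase}, $y = Y(m_{+} - \tau)$ with $\tau \geq \tau_{1}$ and $\tau \to 0$. The definition of $\lambda$ then gives
\[ F(y) \geq (\lambda\sigma - o(1))\tau_{1} = \kappa V - o(\kappa), \]
which implies \eqref{lastStep}.

Finally, \eqref{cost} and \eqref{dilation} give $F(x) \geq -\Lambda\ell^{2}T + \Lambda\ell^{2}\tau_{0} - o(\kappa)$. Since $\tau_{0} \geq \kappa T$, this contradicts \eqref{normal}.
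\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
Fix $x \in \W$ and $0 < \beta' < \beta$, and let $\eta < \beta'$ be small. Let $u$ minimise $\bar{g}(r) - \beta'r$ on $[0,1]$. Then $\beta u - 2\eta \leq \bar{g}(u) \leq \beta'u$, so $u \leq 2\eta/(\beta - \beta')$. The tuple $(u,x,\beta',(\beta'/\beta)p)$ is admissible, and $B_{u}(x)$ lies within distance $O(u)$ of the diagonal. Apply Proposition \ref{general}, let $\eta \to 0$, and then let $\beta' \to \beta$.
\end{proof}

\section{Proof of the main result}

For $\alpha \in (0,3]$ and $\beta \in (0,1]$, define $p = p(\alpha,\beta) \in \bP(\beta)$ by
\[ p_{j} := \min\{1,(\xi - j\beta)_{+}\}, \qquad j = 1,2,3, \]
where $\xi \in \R$ is chosen so that $p_{1} + p_{2} + p_{3} = \alpha$. Separating cases according to which coordinates equal $0$ or $1$, one finds that
\begin{align*}
s_{1}(\alpha,\beta) & := p_{1} = \min\{\alpha,\, \tfrac{\alpha + \beta}{2},\, \tfrac{\alpha}{3} + \beta,\, 1\},\\
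s_{2}(\alpha,\beta) & := p_{1} + p_{2} = \min\{\alpha,\, \tfrac{2\alpha}{3} + \beta,\, \tfrac{1 + \alpha + \beta}{2},\, 2\}.
\end{align*}
Theorem \ref{main} is a consequence of the following statement.

\begin{thm}\label{mainFrame}
Let $(v_{1},v_{2},v_{3})$ be a frame satisfying \eqref{frenet} on a compact interval $J$. Let $k \in \{1,2\}$, and write $\Pi_{\theta}(z) := (v_{j}(\theta) \cdot z)_{j \leq k} \in \R^{k}$. If $K \subset \R^{3}$ is analytic, $0 < \alpha < \Hd K$, $\beta \in (0,1]$ and $0 < s < s_{k}(\alpha,\beta)$, then
\[ \Hd \{\theta \in J : \Hd \Pi_{\theta}(K) < s\} \leq \beta. \]
\end{thm}

\begin{proof}
By Frostman's lemma, and after an affine rescaling, we may assume that $K \subset B(0,\tfrac{1}{2})$ is the compact support of a probability measure $\mu$ with $\mu(B(z,r)) \lesssim r^{\alpha}$. The exceptional set is contained in the $G_{\delta}$-set $E := \{\theta : \mathcal{H}^{s}_{\infty}(\Pi_{\theta}(K)) = 0\}$. Assume that $\Hd E > \beta$. Then a compact subset of $E$ supports a probability measure $\nu$ with $\nu(B(\theta,r)) \lesssim r^{\beta}$.

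Fix a large integer $n_{0}$. For $\theta \in E$, cover $\Pi_{\theta}(K)$ by finitely many open balls whose radii $r_{l}$ have the form $2^{-n}$, $n \geq n_{0}$, and satisfy $\sum r_{l}^{s} \leq 1$. The same cover works for nearby $\theta$. So we may choose the cover to be constant on each piece of a finite Borel partition of the support of $\nu$. For some $n \geq n_{0}$, the set $G$ of pairs $(z,\theta)$ such that $z \in K$ and $\Pi_{\theta}(z)$ lies in a ball of radius $\delta := 2^{-n}$ from the cover satisfies $(\mu \times \nu)(G) \gtrsim n^{-2}$. Let $n_{0} \to \infty$, and let $h$ be the profile given by Proposition \ref{construction}.

Put $x := (1,0,0)$ if $k = 1$, and $x := (1,1,0)$ if $k = 2$. Every section $G^{\theta}$ is covered by $O(\delta^{-s})$ boxes $Q_{\theta}(z;x)$ with $z \in G^{\theta}$, and some section has $\mu$-measure $\delta^{o(1)}$. By \eqref{uniform}, $h(x) \leq s$. On the other hand, Theorem \ref{comparison} with $p = p(\alpha,\beta)$ gives
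\[ h(x) \geq p \cdot x + \min_{r \in [0,1]} (h(r,r,r) - \alpha r) \geq s_{k}(\alpha,\beta) > s. \]
This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $J$ is compact and $s > 0$. Since $E^{k}_{s}(K)$ is a countable union of sets $E^{k}_{s'}(K)$ with $s' < s$, we may also assume that $s < \min\{\Hd K,k\}$. If $\beta \in (0,1]$ exceeds the claimed bound, then $s < s_{k}(\alpha,\beta)$ for some $\alpha < \Hd K$. For $k = 1$, apply Theorem \ref{mainFrame} to the frame $(\gamma,\dot{\gamma}/|\dot{\gamma}|,\gamma \times \dot{\gamma}/|\dot{\gamma}|)$. For $k = 2$, apply it to the reversed frame, whose first two vectors span $\gamma(\theta)^{\perp}$.
\end{proof}

It remains to give the examples.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\beta > 0$ be smaller than the right hand side of \eqref{lineBound} or \eqref{planeBound}, so that $s_{k}(\alpha,\beta) < s$. It suffices to find a compact set of dimension $\alpha$ whose exceptional set has dimension at least $\beta$.

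Let $n_{l} := l!$ and $\delta_{l} := 2^{-n_{l}}$. For $q \in [0,1]$, let $Z(q)$ be the compact set of sums $\sum_{n \geq 1} \epsilon_{n}2^{-n}$, $\epsilon_{n} \in \{0,1\}$, such that $\epsilon_{n} = 0$ whenever $qn_{l} < n \leq n_{l}$ for some $l$. In particular, $Z(0) = \{0\}$. At least $qn - o(n)$ of the first $n$ digits are free, so $\Hd Z(q) \geq q$ by the mass distribution principle. Also, $Z(q)$ lies in the $\delta_{l}$-neighbourhood of $2^{-\lfloor qn_{l} \rfloor}\Z$ for every $l$. With $p = p(\alpha,\beta)$, it follows that
\[ K_{0} := Z(p_{1}) \times Z(p_{2}) \times Z(p_{3}) \]
has Hausdorff dimension $\alpha$.

Write $P_{z}(\xi) := z_{1} + z_{2}\xi + z_{3}\xi^{2}$, and let $z \in K_{0}$ and $\xi \in Z(\beta)$. If $i < j$, $p_{i} < 1$ and $p_{j} > 0$, then $p_{i} = p_{j} + (j - i)\beta$. Consequently, $P_{z}(\xi)$ lies within $O(\delta_{l})$ of $2^{-\lfloor p_{1}n_{l} \rfloor}\Z$, and $P_{z}'(\xi)$ lies within $O(\delta_{l})$ of $2^{-\lfloor p_{2}n_{l} \rfloor}\Z$. So, for $\xi \in Z(\beta)$, the images of $K_{0}$ under $z \mapsto P_{z}(\xi)$ and $z \mapsto (P_{z}(\xi),P_{z}'(\xi))$ have dimensions at most $s_{1}(\alpha,\beta)$ and $s_{2}(\alpha,\beta)$, respectively.

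Finally, put $\xi = \tan(\theta/2)$. Then $\gamma(\theta)$ is parallel to $(1 - \xi^{2},2\xi,1 + \xi^{2}) = A(1,\xi,\xi^{2})$ for a fixed invertible matrix $A$. Let $K := (A^{\top})^{-1}K_{0}$. Up to invertible linear maps, the two images above are the projections of $K$ to $\spa \gamma(\theta)$ and to $\spa\{\gamma(\theta),\dot{\gamma}(\theta)\} = \gamma(\theta + \pi)^{\perp}$. Hence $\Hd E^{k}_{s}(K) \geq \Hd Z(\beta) \geq \beta$.
\end{proof}

\end{document}
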